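\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\kk}{\mathrm k}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lk}{lk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Diameter of linearly presented squarefree monomial ideals}
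\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct linearly presented squarefree monomial ideals in $n$ variables whose graph of generators has diameter at least $cn^2/\log n$, and ideals with linear quotients for which this diameter is at least $n^{1.02}$. It follows that no linear Hirsch bound holds for normal, Cohen--Macaulay or shellable simplicial complexes.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that linear syzygies do not force the generators of a squarefree monomial ideal to lie within linear distance of one another. Let $I\subseteq S=\kk[x_1,\ldots,x_n]$ be such an ideal, generated in degree $d$. Its graph $G_I$ has the minimal monomial generators as vertices, two of them being adjacent when their least common multiple has degree $d+1$. The ideal satisfies $N_r$ if $\Tor_i^S(I,\kk)$ is concentrated in degree $d+i$ for all $i<r$. Thus $N_2$ means that $I$ is linearly presented, and it implies that $G_I$ is connected.

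\begin{thm}\label{thm_main}
Let $\kk$ be a field.
\begin{enumerate}
\item For each $r\ge 2$ there is $c>0$ such that, for all large $n$, some squarefree monomial ideal $I\subseteq S$ satisfies $N_r$ and
$$\diam G_I\ge \frac{cn^2}{\log n}.$$
\item For all large $n$, some squarefree monomial ideal $I\subseteq S$ is generated in one degree, has linear quotients, and satisfies
$$\diam G_I\ge n^{1.02}.$$
\end{enumerate}
\end{thm}

The ideals in (2) have a linear resolution over every field. Their construction is explicit, while that in (1) involves one random coloring.

Alexander duality turns the theorem into a statement about simplicial complexes. The diameter of a pure complex is that of its dual graph, in which two facets are adjacent if they differ in one vertex. A pure complex is \emph{normal} if the star of each face, including the empty face, has a connected dual graph. This is Serre's condition $(S_2)$ for its Stanley--Reisner ring.

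\begin{cor}\label{cor_main}
Fix $r\ge2$ and a field $\kk$. For some $c>0$ and all large $n$, there are
\begin{enumerate}
\item a pure complex on $n$ vertices that satisfies $(S_r)$ over $\kk$, hence is normal, and has diameter at least $cn^2/\log n$;
\item a pure shellable complex on $n$ vertices of diameter at least $n^{1.02}$.
\end{enumerate}
\end{cor}

The motivation is the Hirsch problem. Hirsch conjectured that a simplicial $e$-polytope with $n$ vertices has diameter at most $n-e$, and Santos \cite{Sa1} disproved this. The classical upper bounds of Larman \cite{La} and of Kalai and Kleitman \cite{KK} use nothing about the boundary complex except normality: a normal complex whose facets have $e$ vertices has diameter at most $\min\{2^{e-1}n,\ n^{1+\log_2e}\}$, see \cite{EHRR}. This leads to the linear Hirsch problem for complexes. We refer to \cite{Sa2,Ho} for background.

\begin{quest}\label{quest}
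Is there a constant $C$ such that every normal complex on $n$ vertices has diameter at most $Cn$? Does this hold at least for Cohen--Macaulay complexes, or for shellable ones?
\end{quest}

The bound $n-e$ holds for vertex decomposable complexes by Provan and Billera \cite{PB}, and for normal flag complexes by Adiprasito and Benedetti \cite{AB}. Benedetti and Varbaro \cite{BV} studied its analogue for Cohen--Macaulay algebras. Holmes \cite{Ho} gave $(S_2)$ complexes that exceed it by a constant factor.

The superlinear examples that we know of belong to looser abstractions. Eisenbrand, H\"ahnle, Razborov and Rothvo\ss{} \cite{EHRR} built connected layer families of length $\Omega(n^2/\log n)$. Kim \cite{Ki} and Bogart and Kim \cite{BK} obtained superlinear subset partition graphs with further properties. In these models one may pass between sets that differ in many elements, so they are not dual graphs of normal complexes. To our knowledge, no superlinear lower bound was known for any of the three classes in Question \ref{quest}. Corollary \ref{cor_main} answers all three parts in the negative. Its first part is within a logarithmic factor of the quadratic upper bound proposed by H\"ahnle, see \cite{Sa2}.

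Our construction resembles the induction of Dao and Vu \cite{DV} for the regularity of linearly presented ideals. They carry along an auxiliary monomial that loses one variable at a time, keep a squarefree truncation linearly presented, and control each step by a Mayer--Vietoris sequence.\footnote{We use none of the statements of \cite{DV}. The regularity bound in its June 2024 version needs a correction: it gives $2$ for the edge ideal of the pentagon, which has regularity $3$.} We run an induction to build ideals. Its auxiliary object is an ideal in two sets of variables. At each step the degree of its generators drops by one in the first set and rises by one in the second. Each step also attaches a long piece along the auxiliary ideal, and Mayer--Vietoris preserves linearity. All pieces use the same variables, apart from a few, which is why their lengths add up to more than $n$.

Several ingredients come from elsewhere. The use of a shrinking and a growing side, labelled by a sum of indices, and the use of the local lemma to find the labels, are from \cite{EHRR}. The cochain count in Lemma \ref{lem_random} is that of Meshulam and Wallach \cite{MW}. Lemma \ref{lem_subst} concerns a variant of the polyhedral join \cite{Ay}. What we add is to make the labels of several copies form a facet of a given complex. This removes the shortcuts, preserves $N_r$ and shellability, and can be iterated.

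Section \ref{sec_main} develops the construction and then proves both parts of the theorem.

\section{Squarefree monomial ideals of large diameter}\label{sec_main}

Complexes live on a finite ground set $V$, whose elements need not all be vertices, and $S=\kk[x_v\mid v\in V]$. A pure complex has \emph{rank} $e$ if its facets have $e$ elements. We write $\langle F\rangle$ for the set of subsets of $F$, and $[R,F]=\{\sigma\mid R\subseteq\sigma\subseteq F\}$. For collections of sets on disjoint ground sets, put $\cF*\cG=\{\sigma\cup\tau\mid\sigma\in\cF,\ \tau\in\cG\}$.

To a complex $\Delta$ we attach the Alexander dual of its Stanley--Reisner ideal,
$$I(\Delta)=\Big(\prod_{v\notin\sigma}x_v\ \Big|\ \sigma\in\Delta\Big).$$
If $\Delta$ is pure, then $G_{I(\Delta)}$ is its dual graph. Moreover, $I(\Delta)$ satisfies $N_r$ if and only if $\kk[\Delta]$ satisfies $(S_r)$ \cite[Corollary 3.7]{Y}, and it has linear quotients if and only if $\Delta$ is shellable \cite{HHZ}. By Hochster's formula \cite[Corollary 1.40]{MS}, the module $\Tor_i^S(I(\Delta),\kk)$ lives in the squarefree multidegrees $V\setminus\sigma$ with $\sigma\in\Delta$, and
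\begin{equation}\label{eq_hochster}
\Tor_i^S(I(\Delta),\kk)_{V\setminus\sigma}\cong\widetilde H_{i-1}(\lk_\Delta\sigma;\kk).
\end{equation}

A \emph{family} is a difference $\cF=\Delta\setminus\Lambda$ of complexes $\Lambda\subseteq\Delta$. Here $\Lambda$ may be void; all other complexes below contain the empty face. The module $M(\cF)=I(\Delta)/I(\Lambda)$ has as a basis the monomials $u$ with $V\setminus\supp(u)\in\cF$, and depends only on $\cF$. A \emph{filtration} of $\cF$ is a partition $\cF=\cF_1\sqcup\cdots\sqcup\cF_s$ such that $\sigma\in\cF_a$, $\tau\in\cF_b$ and $\sigma\subseteq\tau$ imply $a\le b$. Equivalently, every $\Lambda\cup\cF_1\cup\cdots\cup\cF_a$ is a complex.

\begin{defn}
A family $\cF$ is \emph{shellable of rank $e$} if it has a filtration by intervals $[R,F]$ with $|F|=e$. It is \emph{$r$-linear of rank $e$} if $\Tor_i^S(M(\cF),\kk)$ is concentrated in degree $|V|-e+i$ for all $i<r$.
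\end{defn}

For a complex, these are the usual pure shellability and property $N_r$ of $I(\Delta)$. In both cases the maximal members of $\cF$ have $e$ elements. We treat the two notions together. Until the end of Lemma \ref{lem_key}, the word \emph{good} means either ``shellable'' throughout, or ``$r$-linear'' throughout for a fixed $r\ge2$.

\begin{lem}\label{lem_good}
\begin{enumerate}
\item A family with a filtration by good families of rank $e$ is good of rank $e$.
\item A shellable family of rank $e$ is good of rank $e$.
\item If $\cF$ and $\cG$ are good of ranks $e$ and $e'$, on disjoint ground sets, then $\cF*\cG$ is good of rank $e+e'$.
\end{enumerate}
\end{lem}

\begin{proof}
In the shellable case, concatenate the filtrations for (1), and order the products of intervals lexicographically for (3). Part (2) is trivial.

In the $r$-linear case, a filtration of $\cF$ gives a filtration of $M(\cF)$ with quotients $M(\cF_a)$. So (1) follows from the long exact sequence of $\Tor$. The module $M([R,F])$ is $S/(x_v\mid v\in R)$ with its generator in degree $|V|-|F|$. It has a linear resolution, so (2) follows from (1). Finally, $M(\cF*\cG)=M(\cF)\otimes_\kk M(\cG)$, and (3) is the K\"unneth formula.
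\end{proof}

Taking $\cG=\{\emptyset\}$ in (3), we see that enlarging the ground set preserves goodness. The next definition describes how a label can be stored in many vertices.

\begin{defn}
Let $\cA'\subseteq\cA$ be complexes, with $\cA'$ good of rank $K-1$. A \emph{$q$-splitting of rank $K$} of $(\cA,\cA')$ is a partition
$$\cA\setminus\cA'=\bigsqcup_{z\in Z}\cA(z),\qquad |Z|=q,$$
such that each $\cA'\cup\cA(z)$ is a complex, and both $\cA(z)$ and $\cA'\cup\cA(z)$ are good of rank $K$.
\end{defn}

For example, if $\cA$ consists of $q$ isolated vertices, then $(\cA,\{\emptyset\})$ has a $q$-splitting of rank $1$ into singletons. We call it the \emph{trivial} splitting. If $E$ is a shellable complex on another ground set, then a $q$-splitting of $(\cA,\cA')$ gives one of $(\cA*E,\cA'*E)$, by Lemma \ref{lem_good}(3).

Suppose that $(\cA_i,\cA_i')$, for $1\le i\le m$, are pairs on disjoint ground sets, with splittings of ranks $K_i$ indexed by disjoint sets $Z_i$. For a face $X=X_1\cup\cdots\cup X_m$ of $\cA_1*\cdots*\cA_m$, put
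$$\pi(X)=\{z\mid z\in Z_i\text{ and }X_i\in\cA_i(z)\text{ for some }i\}.$$
This is a \emph{partial transversal}: it has at most one element in each $Z_i$. The map $\pi$ preserves inclusions. Indeed, if $X_i\in\cA_i(z)$ and $X_i\subseteq Y_i\in\cA_i$, then $Y_i\in\cA_i(z')$ for some $z'$, and $z'=z$ because $\cA_i'\cup\cA_i(z')$ is a complex. Put $\kappa=\sum_i(K_i-1)$.

\begin{lem}\label{lem_subst}
Let $\cF$ be a shellable family of rank $e$ consisting of partial transversals. Then $\pi^{-1}(\cF)$ is good of rank $e+\kappa$. If $\cF$ is a complex, then so is $\pi^{-1}(\cF)$, and $\pi$ sends facets to facets, and adjacent facets to equal or adjacent facets.
\end{lem}

\begin{proof}
Since $\pi$ preserves inclusions, preimages of complexes are complexes and preimages of filtrations are filtrations. For the first claim we may therefore assume $\cF=[R,F]$. Then $\pi^{-1}(\cF)$ is the $*$-product of $m$ families. The $i$-th is $\cA_i(z)$ if $R\cap Z_i=\{z\}$, it is $\cA_i'\cup\cA_i(z)$ if $(F\setminus R)\cap Z_i=\{z\}$, and it is $\cA_i'$ if $F\cap Z_i=\emptyset$. Lemma \ref{lem_good}(3) applies.

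Every face $X$ satisfies $|X|\le\kappa+|\pi(X)|$. Hence a facet $X$ has $|\pi(X)|=e$. If $X$ and $Y$ are adjacent facets, then $|\pi(X)\cap\pi(Y)|\ge|\pi(X\cap Y)|\ge e-1$.
\end{proof}

Two splittings can be combined so that the new label is visible only when both old labels are.

\begin{lem}\label{lem_cross}
Let $(\cA,\cA')$ and $(\cB,\cB')$, on disjoint ground sets, have $2q$-splittings of ranks $K$ and $L$. Put
$$\cN=\cA*\cB,\qquad \cN'=(\cA*\cB')\cup(\cA'*\cB).$$
Then $(\cN,\cN')$ has a $q$-splitting of rank $K+L$. Furthermore, $\cA*\cB'$ and $\cN'\setminus(\cA*\cB')$ are good of rank $K+L-1$.
\end{lem}

\begin{proof}
Index the splittings by two copies $U$ and $U'$ of $\ZZ/2q$. Then $\pi$ maps $\cN$ to the complete bipartite graph on $U$ and $U'$, regarded as a complex, and $\cN'$ is the preimage of its $0$-skeleton. For $0\le z<q$, let $E_z$ be the set of edges $\{u,u'\}$ with $u+u'\in\{2z,2z+1\}$. These sets partition the edges. Each $E_z$ is a connected spanning subgraph, because $u$ and $u+1$ in $U$ have the common neighbor $2z-u$ in $U'$. So $E_z$, and its union with the $0$-skeleton, are shellable of rank $2$, while the $0$-skeleton is shellable of rank $1$. By Lemma \ref{lem_subst}, the classes $\pi^{-1}(E_z)$ form the required splitting.

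The last two families are the preimages of the discrete complex on $U$ and of the family of singletons of $U'$. Both are shellable of rank $1$.
\end{proof}

We measure distances by heights.

\begin{defn}
A \emph{height function of length $\ell$} on a pure complex assigns to each facet an integer in $[0,\ell]$, takes both values $0$ and $\ell$, and changes by at most $1$ between adjacent facets. A \emph{track of length $\ell$} is a shellable complex of rank at least $2$, together with a shelling and a height function of length $\ell$ that vanishes on the first facet of the shelling. One facet of height $\ell$ is designated as its \emph{end}. The track has \emph{type $(j,q)$} if its vertices are divided into at most $j$ color classes of size at most $q$, with no two vertices of a face in the same class.
\end{defn}

A height function of length $\ell$ forces the diameter to be at least $\ell$. A path with $2q$ vertices is a track of rank $2$, type $(2,q)$ and length $2q-2$. A simplex with at least two vertices is a track of length $0$.

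\begin{lem}\label{lem_concat}
Let $\Gamma_1,\ldots,\Gamma_m$ be tracks of rank $e$ and lengths $\ell_1,\ldots,\ell_m$, on disjoint vertex sets. They can be joined, without new vertices, into a track of rank $e$ and length $\sum\ell_i$. If every $\Gamma_i$ has type $(j,q)$, then the result can be given type $(j,mq)$.
\end{lem}

\begin{proof}
For $i<m$, let $\{a_1,\ldots,a_e\}$ be the end of $\Gamma_i$, and let $\{b_1,\ldots,b_e\}$ be the first facet of $\Gamma_{i+1}$. Connect them by the \emph{corridor} with facets
$$G_s=\{b_1,\ldots,b_s,a_{s+1},\ldots,a_e\},\qquad 0\le s\le e.$$
After shelling $\Gamma_i$, add the intervals $[\{b_s\},G_s]$ for $s=1,\ldots,e$, and then the intervals of $\Gamma_{i+1}$ other than its first. This is a shelling.

Raise the heights on $\Gamma_i$ by $\ell_1+\cdots+\ell_{i-1}$, and give the corridor after $\Gamma_i$ the constant height $\ell_1+\cdots+\ell_i$. Consider two adjacent facets that do not lie in a common corridor. Their intersection is nonempty, since $e\ge2$, and lies in the vertex set of a single $\Gamma_i$. Replace each of the two that is not in $\Gamma_i$ by the terminal facet of its corridor that is in $\Gamma_i$. The heights do not change, and the new facets still contain the intersection. They are thus equal or adjacent in $\Gamma_i$, so the heights differ by at most $1$.

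For the last claim, rename the colors of $\Gamma_2,\ldots,\Gamma_m$ in turn so that $b_s$ has the color of $a_s$ in every corridor.
\end{proof}

We come to the main step of the construction.

\begin{lem}\label{lem_key}
Let $\cA_0\supseteq\cdots\supseteq\cA_T$ and $\cB_0\subseteq\cdots\subseteq\cB_T$ be complexes on disjoint sets $A$ and $B$, where $T\ge1$. Assume that for $1\le t\le T$,
\begin{enumerate}
\item[(a)] the pairs $(\cA_{t-1},\cA_t)$ and $(\cB_t,\cB_{t-1})$ have $2q_t$-splittings;
\item[(b)] there is a track $\Gamma_t$ of rank $e$, type $(j,q_t)$ and length $\ell_t$.
\end{enumerate}
Let $V$ be the disjoint union of $j$ copies of $A\sqcup B$ and of $e$-element sets $D_0,\ldots,D_T$. Then there is a good complex $\Delta$ on $V$ with a height function of length $\ell_1+\cdots+\ell_T$. Each face of $\Delta$ meets every copy of $A\sqcup B$ in a face of $\cA_0*\cB_T$, and meets at most one of the sets $D_t$. If good means shellable, then $\Delta$ is a track.
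\end{lem}

\begin{proof}
Put
$$\cM_t=\cA_t*\cB_t,\qquad \cN_t=\cA_{t-1}*\cB_t,\qquad \cN_t'=\cM_{t-1}\cup\cM_t .$$
By (a), all $\cM_t$ are pure of the same rank $\mu$. By Lemma \ref{lem_cross}, the pair $(\cN_t,\cN_t')$ has a $q_t$-splitting of rank $\mu+1$, and $\cM_{t-1}$ and $\cN_t'\setminus\cM_{t-1}$ are good of rank $\mu$. Let $\bM_t$ and $\bN_t'$ be the joins of $j$ copies of $\cM_t$ and of $\cN_t'$, one on each copy of $A\sqcup B$. We proceed in four steps.

\medskip
\noindent\textbf{Step 1.} The pieces $\Delta_t$. Join $\langle D_{t-1}\rangle$, $\Gamma_t$ and $\langle D_t\rangle$, in this order, by Lemma \ref{lem_concat}. We get a track $\Gamma_t^+$ of length $\ell_t$ whose first facet is $D_{t-1}$. Its facets meeting $D_{t-1}$ have height $0$, those meeting $D_t$ have height $\ell_t$, and none meets both sets.

Regard the $i$-th color class of $\Gamma_t$ as a subset of the index set of the splitting of the $i$-th copy of $(\cN_t,\cN_t')$. Regard each element of $D_{t-1}\cup D_t$ as the index of its own trivial $1$-splitting. The faces of $\Gamma_t^+$ are then partial transversals. Let $\pi_t$ be the resulting map, and put
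$$\Delta_t=\pi_t^{-1}(\Gamma_t^+),\qquad \Delta=\Delta_1\cup\cdots\cup\Delta_T .$$
By Lemma \ref{lem_subst}, each $\Delta_t$ is pure of rank $e+j\mu$. The assertion about the faces of $\Delta$ is clear from the construction. Note also that
\begin{equation}\label{eq_ends}
\pi_t^{-1}\langle D_{t-1}\rangle=\langle D_{t-1}\rangle*\bN_t',\qquad \pi_t^{-1}\langle D_t\rangle=\langle D_t\rangle*\bN_t'.
\end{equation}

\medskip
\noindent\textbf{Step 2.} Their intersections. We claim that for $2\le t\le T$,
\begin{equation}\label{eq_meet}
(\Delta_1\cup\cdots\cup\Delta_{t-1})\cap\Delta_t=\langle D_{t-1}\rangle*\bM_{t-1}.
\end{equation}
Let $X\in\Delta_s\cap\Delta_t$ with $s<t$. Since $X\in\Delta_t$, it meets each copy of $A$ in a face of $\cA_{t-1}$. Since $X\in\Delta_s$, it meets each copy of $B$ in a face of $\cB_s\subseteq\cB_{t-1}$. Its other vertices lie in $(D_{s-1}\cup D_s)\cap(D_{t-1}\cup D_t)\subseteq D_{t-1}$. This proves one inclusion. The other follows from \eqref{eq_ends}, because $\bM_{t-1}$ lies in both $\bN_{t-1}'$ and $\bN_t'$.

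\medskip
\noindent\textbf{Step 3.} The union is good. By \eqref{eq_meet}, the complex $\Delta$ has the filtration that starts with $\langle D_0\rangle*\bM_0$ and continues, for $t=1,\ldots,T$, with the two families
$$\langle D_{t-1}\rangle*(\bN_t'\setminus\bM_{t-1})\qquad\text{and}\qquad \pi_t^{-1}\big(\Gamma_t^+\setminus\langle D_{t-1}\rangle\big).$$
The initial term is good of rank $e+j\mu$ by Lemma \ref{lem_good}(3). The family $\bN_t'\setminus\bM_{t-1}$ is filtered by
$$(\cN_t')^{*(i-1)}*(\cN_t'\setminus\cM_{t-1})*(\cM_{t-1})^{*(j-i)},\qquad i=1,\ldots,j,$$
so it is good of rank $j\mu$. The family $\Gamma_t^+\setminus\langle D_{t-1}\rangle$ is shellable of rank $e$, because the shelling of $\Gamma_t^+$ starts with $D_{t-1}$. Its preimage is good of rank $e+j\mu$ by Lemma \ref{lem_subst}. Hence $\Delta$ is good, by Lemma \ref{lem_good}(1). In the shellable case, the first facet of the resulting shelling contains $D_0$.

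\medskip
\noindent\textbf{Step 4.} Heights. Let $h_t$ be the height function of $\Gamma_t^+$. For a facet $X$ of $\Delta_t$, put
$$h(X)=\ell_1+\cdots+\ell_{t-1}+h_t(\pi_t(X)).$$
By Lemma \ref{lem_subst}, this changes by at most $1$ between adjacent facets of $\Delta_t$. Now let $X\in\Delta_s$ and $Y\in\Delta_t$ be equal or adjacent facets, with $s<t$. Then $|X\cap Y|\ge e+j\mu-1>j\mu$. By \eqref{eq_meet}, the face $X\cap Y$ contains a vertex of $D_{t-1}$. It follows that $s=t-1$, that $h_s(\pi_s(X))=\ell_s$, and that $h_t(\pi_t(Y))=0$. So the two formulas give the same value.

Thus $h$ is well defined and changes by at most $1$ along every edge of the dual graph of $\Delta$. It equals $0$ on the facets containing $D_0$, and $\ell_1+\cdots+\ell_T$ on those containing $D_T$.
\end{proof}

\begin{rem}
One label would not suffice. With $e=1$, removing a single vertex from a facet can erase its label, and the remaining face may then lie in facets of all heights. With $e\ge2$, some other label survives and determines the height up to one.
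\end{rem}

For the first part of the theorem we need splittings with many classes. Let $\cU_K$ be the complex of all subsets of size at most $K$ of a set with $Q$ elements. It is shellable. We write $\log$ for the natural logarithm.

\begin{lem}\label{lem_random}
Let good mean $r$-linear, and let $Q$ be large in terms of $r$ and the characteristic of $\kk$. If
$$1\le K\le \frac Q2\qquad\text{and}\qquad 1\le w\le\frac{Q}{2r(3r+2)\log Q},$$
then $(\cU_K,\cU_{K-1})$ has a $w$-splitting of rank $K$.
\end{lem}

\begin{proof}
Give each $K$-set one of $w$ colors, uniformly and independently, and let $\cA(z)$ consist of the sets of color $z$. This family is a union of one-element intervals, so it is good of rank $K$. We must arrange that each complex $\cU_{K-1}\cup\cA(z)$ is good of rank $K$ as well.

Let $\sigma$ be a face of this complex, put $b=K-|\sigma|$, and let $Y$ be its link. If $b=0$, then $Y=\{\emptyset\}$. If $b\ge1$, then $Y$ lives on $N=Q-|\sigma|\ge Q/2$ points, contains all their subsets of size less than $b$, and has no face of size greater than $b$. So its reduced homology lies in degrees $b-2$ and $b-1$. By \eqref{eq_hochster}, it suffices to have $\widetilde H_{b-2}(Y;\kk)=0$ whenever $1\le b\le r$. Let $p$ be the characteristic of $\kk$ if it is positive, and let $p=2$ otherwise. By universal coefficients, it is enough to avoid all the events
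$$E_{\sigma,z}:\quad \widetilde H^{b-2}(Y;\mathbb F_p)\ne0,\qquad 1\le b\le r .$$

If $E_{\sigma,z}$ occurs, there is a cochain $\varphi$ on the $(b-1)$-sets that is not a coboundary and whose coboundary $\delta\varphi$, taken in the full simplex, vanishes on the $b$-sets of $Y$. Choose $\varphi$ with support of least size $m\ge1$ in its class modulo coboundaries. For a point $v$, put $\varphi_v(\tau)=\varphi(v\tau)$, with $\varphi_v=0$ if $b=1$. The cochain $\varphi-\delta\varphi_v$ vanishes on the sets containing $v$, and takes the value $\delta\varphi(v\tau)$ on any other set $\tau$. By minimality, at least $m$ sets in the support of $\delta\varphi$ contain $v$. Summing over $v$, this support has at least $mN/b\ge mQ/2r$ members.

For a fixed such $\varphi$, the probability that none of these members lies in $Y$ is at most $\exp(-mQ/2rw)\le Q^{-(3r+2)m}$. There are at most $(pQ^{r-1})^m$ cochains with support of size $m$. Hence, for large $Q$,
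$$\Pr(E_{\sigma,z})\le\sum_{m\ge1}\big(pQ^{-2r-3}\big)^m\le 2pQ^{-2r-3}.$$

The event $E_{\sigma,z}$ depends only on the colors of the $K$-sets containing $\sigma$. If $\sigma$ and $\sigma'$ have size at least $K-r$ and lie in a common $K$-set, then $|\sigma\setminus\sigma'|\le r$ and $|\sigma'\setminus\sigma|\le r$. So each event is mutually independent of all but at most $(Q+1)^{2r+1}$ of the others. By the Lov\'asz local lemma \cite[Chapter 5]{AS}, all events can be avoided if four times the product of these two bounds is at most $1$. This holds for large $Q$.
\end{proof}

For the second part we use only explicit splittings, and apply Lemma \ref{lem_key} repeatedly. One round has the following effect.

\begin{lem}\label{lem_round}
If there is a track of type $(j,q)$ and length $\ell$, with $q\ge2^{54}$, then there is a track of type $(2^{57}j,\,4q)$ and length $87\cdot2^{54}\ell$.
\end{lem}

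\begin{proof}
Let good mean shellable, and let $e\le j$ be the rank of the given track.

\medskip
\noindent\textbf{Step 1.} Merging two blocks. A \emph{pool} is a set of $2^{48}\cdot4q$ points, halved repeatedly $48$ times. The sets obtained are its \emph{blocks}. A block has \emph{level} $i$ if its size is $2^i\cdot4q$, where $0\le i\le48$. To a partition of some disjoint pools into blocks, attach the complex of its partial transversals. This is a join of discrete complexes, so it is shellable.

Suppose that two parts $a$ and $a'$ of level $i$ are the halves of a block, and merge them. Write $\cA$ and $\cA'$ for the complexes before and after the merge. Viewing blocks as discrete complexes, we have
$$(\cA,\cA')=\big(a*a'*E,\ (a\cup a')*E\big),$$
where $E$ is the complex of the other parts. Lemma \ref{lem_cross}, applied to the trivial splittings of $a$ and $a'$, shows that $(\cA,\cA')$ has a $(2\cdot2^iq)$-splitting.

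\medskip
\noindent\textbf{Step 2.} The two chains. Let $A$ be the disjoint union of pools $A_1,\ldots,A_{232}$, and let $B$ be that of pools $B_1,\ldots,B_{279}$. At the start, partition each $A_x$ into blocks of level $0$, and each $B_y$ into blocks of level $\min\{y,48\}$. Run through the pairs $(x,i)$ with $1\le x\le232$ and $0\le i\le47$ in lexicographic order. For each pair make $2^{47-i}$ moves. One move merges two halves of level $i$ in $A_x$, and cuts one part of level $i+1$ in $B_{x+i}$ into its halves.

These moves are possible. The pool $A_x$ is used with $i=0,1,\ldots,47$ in increasing order. The pool $B_y$ is used with $i=y-x$, so with consecutive decreasing values of $i$ starting from $\min\{y,48\}-1$. Hence, just before the pair $(x,i)$, the pool $A_x$ is partitioned into all its blocks of level $i$, and $B_{x+i}$ into its $2^{47-i}$ blocks of level $i+1$.

There are $T=232(2^{48}-1)<2^{56}$ moves. Let $\cA_t$ and $\cB_t$ be the complexes of the partitions after $t$ moves. By Step 1, condition (a) of Lemma \ref{lem_key} holds with $q_t=2^iq$, where $i$ is the level belonging to move $t$. By Lemma \ref{lem_concat}, condition (b) holds with $\ell_t=2^i\ell$.

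\medskip
\noindent\textbf{Step 3.} Length and type. Lemma \ref{lem_key} gives a track $\Delta$. Each pair $(x,i)$ contributes $2^{47-i}\cdot2^i\ell$ to its length, for a total of
$$232\cdot48\cdot2^{47}\ell=87\cdot2^{54}\ell .$$
As color classes take the blocks of level $0$ in the $j$ copies of $A\sqcup B$. Take $e$ further classes, which partition $D_0\cup\cdots\cup D_T$ and contain one element of each $D_t$. By the description of the faces in Lemma \ref{lem_key}, no face has two vertices in one class. There are $511\cdot2^{48}j+e\le2^{57}j$ classes, each of size at most $\max\{4q,T+1\}=4q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
In each part we find a good complex $\Delta$ on a ground set with at most $n$ elements, carrying a long height function. We then enlarge the ground set to $n$ elements and take $I=I(\Delta)$.

\medskip
\noindent\textbf{Part (1).} Let good mean $r$-linear. Put
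$$Q=\Big\lfloor\frac{n-2}{5}\Big\rfloor,\qquad T=\Big\lfloor\frac Q2\Big\rfloor,\qquad q=\Big\lfloor\frac{Q}{4r(3r+2)\log Q}\Big\rfloor .$$
On disjoint sets $A$ and $B$ of size $Q$, take $\cA_t=\cU_{T-t}$ and $\cB_t=\cU_t$. For large $n$, Lemma \ref{lem_random} with $w=2q$ gives condition (a) of Lemma \ref{lem_key} with $q_t=q$. For (b), let each $\Gamma_t$ be a path with $2q$ vertices, so that $e=j=2$. We obtain an $r$-linear complex on $4Q+2(T+1)\le n$ points with a height function of length $T(2q-2)$. This is at least $cn^2/\log n$ for some $c>0$ and all large $n$.

\medskip
\noindent\textbf{Part (2).} Start with a path on $2^{55}$ vertices, which is a track of type $(2,2^{54})$, and apply Lemma \ref{lem_round} $m$ times. The result is a shellable complex with at most $2^{55+59m}$ vertices. Since $87>2^{6.4}$, its diameter is at least $2^{60.4m}$. Given $n$, choose the largest $m$ with $2^{55+59m}\le n$. Then $n<2^{114+59m}$. As $1.02\cdot59<60.4$, the diameter is at least $n^{1.02}$ for all large $n$.
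\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
Take the complexes constructed above, and add cone points until there are exactly $n$ vertices. Coning preserves the dual graph, and it preserves goodness by Lemma \ref{lem_good}(3). The $r$-linear complexes satisfy $(S_r)$ by \cite[Corollary 3.7]{Y}.
\end{proof}

\begin{rem}
The exponent $1.02$ is not optimized, but the argument for part (1) cannot give shellable complexes. A Cohen--Macaulay complex of rank $K$ between $\cU_{K-1}$ and $\cU_K$ has at least $\binom{Q-1}{K-1}$ facets. So a shellable splitting of $(\cU_K,\cU_{K-1})$ has at most $Q/K$ classes. We do not know whether Cohen--Macaulay complexes can have diameter $n^{2-o(1)}$.
\end{rem}

\begin{rem}
Our complexes are not pseudomanifolds, since many of their codimension one faces lie in more than two facets. The results therefore do not decide the linear Hirsch problem for spheres or polytopes. They are also compatible with a polynomial upper bound for all normal complexes.
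\end{rem}

\end{document}
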